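\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hess}{Hess}
\begin{document}

\begin{center}
{\Large On exotic spheres whose injectivity radius}

\vspace{0.1in}

{\Large is almost equal to their diameter}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{0.3in}

{\bf 1. Introduction}

A closed Riemannian manifold $M$ of dimension $n\geq 2$ satisfies $\inj M\leq \diam M$, and it is called a Blaschke manifold when equality holds. The almost Blaschke problem asks whether $M$ must resemble a compact symmetric space of rank one as soon as
$$\frac{\inj M}{\diam M}>1-\epsilon(n).$$
We show that the answer is negative if resemblance means diffeomorphism. {\it For $n\neq4$ and any $\epsilon>0$, every smooth manifold homeomorphic to $S^n$ carries a metric with sectional curvature $K\leq 1$, injectivity radius $\pi$ and diameter less than $\pi+\epsilon$.} The volume can be kept bounded as $\epsilon\to0$. The answer is also negative, in every dimension $n\geq2$, if resemblance means closeness in the Gromov--Hausdorff distance. We do not decide the weaker forms of the problem, which concern the homeomorphism type or the cohomology ring.

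In the case of equality there is no such freedom. A Blaschke manifold homeomorphic to a sphere is round, by the work of Green, Berger, Kazdan, Weinstein and Yang (see [1], [2], [8]). According to the recent preprint [10], every Blaschke manifold is a symmetric space of rank one. The case of almost equality was studied by Durumeric [5]. He obtained restrictions on the fundamental group and the cohomology when $\epsilon$ is allowed to depend on a lower bound for the normalized sectional curvature. As for exotic spheres, Weinstein observed that they carry metrics which satisfy the Blaschke condition at one point ([2], Appendix C). That construction gives no control of the injectivity radius at the other points.

Our model is the spherical suspension of a round sphere of large radius. This singular space has diameter $\pi$, and by a theorem of Berestovskii it is CAT(1) ([3], Chapter II.3). Its two cone points have large angles, so they can be smoothed by inserting very small caps of negative curvature. One of the caps has room for an exotic twist, which we put there by the method of Farrell and Jones [6]. The injectivity radius of the resulting manifold is found from the convexity of the distance to the poles, together with a study of the shortest geodesic which leaves the equator and returns to it.

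\vspace{0.2in}

{\bf 2. Preliminaries}

All manifolds, metrics and diffeomorphisms are smooth. We write $S$ for the unit sphere in $\R^n$ and $h$ for its standard metric.

Let $\varphi:S\to S$ be an orientation preserving diffeomorphism and let $L>0$. Take two copies of the open ball of radius $L$ in $\R^n$. For $0<r<L$ and $x\in S$, identify the point $rx$ of the first copy with the point $(L-r)\varphi(x)$ of the second. The result is a closed manifold $\Sigma_\varphi$, called a {\sl twisted sphere}. It is the union of two discs glued by $\varphi$, and its diffeomorphism type does not depend on $L$. We denote the centres of the two balls by $p$ and $q$. The polar coordinates $(r,x)$ of the first ball identify $\Sigma_\varphi\setminus\{p,q\}$ with $(0,L)\times S$.

For $n\neq 4$, every smooth manifold homeomorphic to $S^n$ is diffeomorphic to a twisted sphere. For $n\geq5$ this is a consequence of Smale's $h$-cobordism theorem ([9], \S9), and for $n=2,3$ the smooth structure is unique.

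{\bf Remark 2.1.} We use three standard facts (see [1], [4]).

(a) If $M$ is closed and $K\leq 1$, then the endpoints of a geodesic of length less than $\pi$ are not conjugate along it. By Klingenberg's lemma, if moreover every nonconstant closed geodesic has length at least $2\pi$, then $\inj M\geq\pi$.

(b) For a metric $dr^2+G_r$, where $G_r$ is a family of metrics on $S$, the curves $x={\rm const}$ are geodesics, and $\Hess r=\frac12\partial_rG_r$.

(c) If $h'$ is isometric to $h$, then every sectional curvature of $dr^2+f(r)^2h'$ is a convex combination of
$$-\frac{f''}{f}\qquad\hbox{and}\qquad\frac{1-f'^2}{f^2}.$$
In particular $K\leq1$ wherever $f>0$, $f''+f\geq0$ and $f^2+f'^2\geq1$.

Fix a smooth function $\beta:\R\to[0,1]$ which equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$, and put
$$h_s=(1-\beta(s))\,h+\beta(s)\,\varphi^*h .$$
The next lemma is the device of Farrell and Jones [6]. We include a proof of the form that we need.

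{\bf Lemma 2.2.} {\it There is $T_0=T_0(\varphi)\geq1$ such that, for $T\geq T_0$, the metric on $\R^n$ given in polar coordinates by
$$dt^2+\sinh^2t\;h_{t/T}$$
has negative sectional curvature, and $\partial_t(\sinh^2t\;h_{t/T})$ is positive definite for all $t>0$.}

P r o o f. Choose $C$ such that $\partial_sh_s\geq -Ch_s$ for all $s$. Then
$$\partial_t(\sinh^2t\;h_{t/T})\geq\Big(2\coth t-\frac CT\Big)\sinh^2t\;h_{t/T},$$
which is positive definite for $T\geq C$.

For $t<T$ and for $t>2T$ the metric has constant curvature $-1$. Suppose that the assertion about the curvature is false. Then there are numbers $T_j\to\infty$ and points $(t_j,x_j)$, with $T_j\leq t_j\leq2T_j$, at which the corresponding metrics have a nonnegative sectional curvature. After passing to a subsequence, $t_j/T_j\to s_\infty$ and $x_j\to x_\infty$.

Take a chart of $S$ around $x_\infty$, and write $h_s=\sum h_{kl}(s,x)\,dx^kdx^l$ in it. Introduce new coordinates $(\tau,y)$ by
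$$t=t_j+\tau,\qquad x=x_j+\frac{y}{\sinh t_j}.$$
The $j$-th metric becomes
$$d\tau^2+\frac{\sinh^2(t_j+\tau)}{\sinh^2t_j}\sum h_{kl}\Big(\frac{t_j+\tau}{T_j},\,x_j+\frac y{\sinh t_j}\Big)\,dy^kdy^l .$$
On compact sets these metrics converge, with all derivatives, to
$$d\tau^2+e^{2\tau}\sum h_{kl}(s_\infty,x_\infty)\,dy^kdy^l ,$$
which has constant curvature $-1$. So all sectional curvatures at $(t_j,x_j)$ tend to $-1$, a contradiction. \hfill$\Box$

We also need a warping function which starts as that of a hyperbolic space and very soon becomes a multiple of a sine.

{\bf Lemma 2.3.} {\it Let $T\geq1$ and $\delta>0$, and suppose that $\rho=(2T+1)\delta<1$. Then there are numbers $a$ and $R$ with
$$0<a<\rho,\qquad \cosh 2T\leq R\leq e^{2T+1},$$
and a smooth function $f:[0,\infty)\to\R$, such that:

(i) $f(r)=\delta\sinh(r/\delta)$ for $0\leq r\leq2T\delta$;

(ii) $f(r)=R\sin(r-a)$ for $r\geq\rho$;

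(iii) on the interval $(0,a+\pi/2)$ we have $f>0$, $f'>0$, $f''+f\geq0$ and $1\leq f^2+f'^2\leq R^2$.}

P r o o f. Choose a smooth function $\kappa$ with $-1\leq\kappa\leq\delta^{-2}$, which equals $\delta^{-2}$ on $[0,2T\delta]$ and $-1$ on $[\rho,\infty)$. Let $f$ be the solution of
$$f''=\kappa f,\qquad f(0)=0,\qquad f'(0)=1 .$$
Then (i) holds. The function $u=f''+f=(\kappa+1)f$ vanishes on $[\rho,\infty)$, and variation of constants gives
\begin{align*}
f(r)&=\sin r+\int_0^r\sin(r-s)\,u(s)\,ds,\\
f'(r)&=\cos r+\int_0^r\cos(r-s)\,u(s)\,ds .
\end{align*}
As long as $f$ is positive we have $u\geq0$. Since $\rho<\pi/2$, the first formula shows that $f$ cannot have a first zero in $(0,\rho]$. Hence $f>0$, $u\geq0$ and $f'>0$ on $(0,\rho]$.

Consider the complex number
$$Z=1+\int_0^\rho e^{-is}u(s)\,ds .$$
The function $u$ is nonnegative and not identically zero, so $Z=Re^{-ia}$ with $R>0$ and $0<a<\rho$. For $r\geq\rho$ we get $f(r)={\rm Im}\,(e^{ir}Z)$, which is (ii). It follows that $f$ and $f'$ are positive on $[\rho,a+\pi/2)$ as well.

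We have $(f^2+f'^2)'=2f'u$. So $f^2+f'^2$ increases from $1$ to $R^2$ on $[0,\rho]$ and is constant afterwards. This proves (iii), and it also gives $R\geq f'(2T\delta)=\cosh2T$.

Finally, $P=f/\delta+f'$ satisfies $P(0)=1$ and $P'\leq P/\delta$ on $[0,\rho]$. Since $\delta<1$, we obtain
$$R\leq f(\rho)+f'(\rho)\leq P(\rho)\leq e^{2T+1}.$$
\hfill$\Box$

\vspace{0.2in}

{\bf 3. Main results}

Both theorems rest on the following criterion. It requires no rotational symmetry away from the equator.

{\bf Proposition 3.1.} {\it Let $L\geq\pi$, and let $M=\Sigma_\varphi$ carry a metric with $K\leq1$ which has the form $dr^2+G_r$ on $(0,L)\times S$. Assume that:

(i) $\partial_rG_r$ is positive definite for $r<L/2$ and negative definite for $r>L/2$;

(ii) for $r$ near $L/2$ we have $G_r=R^2\cos^2(r-L/2)\,h'$, where $R\geq1$ and $h'$ is isometric to $h$.

Then $\diam M=L$ and $\inj M=\pi$. Moreover, a geodesic of length less than $\pi$ whose endpoints lie on the equator $E=\{r=L/2\}$ is contained in $E$.}

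P r o o f. The distances from $p$ and from $q$ are $r$ and $L-r$. Any two points $x,y$ are therefore joined through $p$ by a path of length $r(x)+r(y)$, and through $q$ by a path of length $2L-r(x)-r(y)$. One of these lengths is at most $L$. Since $d(p,q)=L$, we have $\diam M=L$.

Put $z=r-L/2$, and choose $b\in(0,\pi/2)$ so that the formula in (ii) holds on a neighborhood of the band $|z|\leq b$. The equator is totally geodesic, and it is a round sphere of radius $R$. In particular, a geodesic which is not contained in $E$ is transversal to $E$ wherever it meets it.

In the band, Remark 2.1(b) gives $\Hess z=-\tan z\cdot G_r$, and so
$$\Hess(\sin z)=-\sin z\cdot(dz^2+G_r).$$
Let $\gamma$ be a unit speed geodesic which leaves $E$ at time $0$ at an angle $\theta\in(0,\pi/2]$. For as long as $\gamma$ stays in the band, we have
$$\sin z(\gamma(t))=\pm\sin\theta\,\sin t. \eqno(3.2)$$
This applies at least for $0\leq t\leq b$. If $\theta<b$ it applies for all $t$, and then $\gamma$ first returns to $E$ at time $\pi$.

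Call a nonconstant geodesic segment a {\sl chord} if its endpoints lie on $E$ and its interior is disjoint from $E$. A chord need not be minimizing. We claim that
$$\hbox{\it every chord has length at least }\pi. \eqno(3.3)$$

Suppose that the infimum $\ell$ of the lengths of chords is less than $\pi$. By (3.2) we have $\ell\geq b$, and a chord of length less than $\pi$ meets $E$ at angles at least $b$ at both ends. Take a sequence of unit speed chords whose lengths tend to $\ell$. After passing to a subsequence, they lie on the same side of $E$ and converge to a geodesic $\gamma:[0,\ell]\to M$. This geodesic lies in a closed hemisphere, and it meets $E$ transversally at its endpoints. At an interior point on $E$ it would be tangent to $E$, which is impossible. Thus $\gamma$ is a chord of least length.

Since $\ell<\pi$, the endpoints of $\gamma$ are not conjugate. By the inverse function theorem, $\gamma$ belongs to a smooth family of geodesics $\gamma_{x,y}$ from $x$ to $y$, where $(x,y)$ ranges over a neighborhood of $(\gamma(0),\gamma(\ell))$ in $E\times E$. If this neighborhood is small, all the $\gamma_{x,y}$ are chords, by the transversality at the endpoints. Hence their length has a local minimum at $\gamma$, and the first variation formula shows that $\gamma$ is perpendicular to $E$.

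A geodesic which leaves $E$ perpendicularly follows a curve $x={\rm const}$, and it reaches $p$ or $q$ at time $L/2$. It needs time at least $L/2$ to come back to $E$. So $\ell\geq L\geq\pi$, a contradiction. This proves (3.3).

A geodesic with endpoints on $E$ which is not contained in $E$ contains a chord. So (3.3) gives the last assertion of the proposition.

Now let $c$ be a nonconstant closed geodesic. Suppose first that it does not meet $E$, say that it lies in $\{r<L/2\}$. At a point where $r\circ c$ is maximal we have $r>0$, and $\dot c$ is perpendicular to $\partial_r$. There
$$(r\circ c)''=\tfrac12\,\partial_rG_r(\dot c,\dot c)>0$$
by (i), which is impossible at a maximum. The other hemisphere is excluded in the same way, using the minimum of $r\circ c$.

So $c$ meets $E$. If it is contained in $E$, its length is at least $2\pi R\geq2\pi$. Otherwise it crosses $E$ transversally, so it contains a chord in each hemisphere, and its length is at least $2\pi$ by (3.3). Remark 2.1(a) now gives $\inj M\geq\pi$.

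Finally, along a unit speed geodesic of $E$ the field $\partial_r$ is parallel, and by (ii) the field $\sin t\cdot\partial_r$ is a Jacobi field. So there are conjugate points at time $\pi$, and $\inj M=\pi$. \hfill$\Box$

\vspace{0.1in}

{\bf Theorem 3.4.} {\it Let $M$ be a twisted sphere of dimension $n\geq2$. There is a constant $V$ such that, for every $\epsilon>0$, the manifold $M$ carries a Riemannian metric with
$$K\leq1,\qquad \inj M=\pi,\qquad \diam M<\pi+\epsilon,\qquad \vol M\leq V .$$}

P r o o f. Write $M=\Sigma_\varphi$ and fix $T\geq T_0(\varphi)$. Choose $\delta>0$ so small that
$$\rho=(2T+1)\delta<\min(1,\epsilon/2).$$
Let $f$, $a$ and $R$ be given by Lemma 2.3, and put $L=\pi+2a$. On $(0,L)\times S$ consider the metric $dr^2+G_r$, where
$$G_r=\begin{cases} f(r)^2\,h_{r/(T\delta)}, & 0<r\leq L/2,\\[2pt] f(L-r)^2\,\varphi^*h, & L/2\leq r<L.\end{cases}$$

We first check smoothness. For $r\geq2T\delta$ we have $h_{r/(T\delta)}=\varphi^*h$. Since $L/2=a+\pi/2$, Lemma 2.3(ii) gives
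$$G_r=R^2\cos^2(r-L/2)\,\varphi^*h\qquad\hbox{for }\rho\leq r\leq L-\rho . \eqno(3.5)$$
So the metric is smooth across the equator. For $r<T\delta$ it equals
$$dr^2+\delta^2\sinh^2(r/\delta)\,h .$$
This is the metric of constant curvature $-\delta^{-2}$ in the polar coordinates of the first ball, so it extends smoothly over $p$. Near $q$ the metric has the same expression in the polar coordinates $(L-r,\varphi(x))$ of the second ball, so it extends smoothly over $q$.

Next we check the hypotheses of Proposition 3.1. On the cap $r\leq2T\delta$, the substitution $r=\delta t$ turns our metric into $\delta^2$ times the metric of Lemma 2.2. There the curvature is negative, and $\partial_rG_r$ is positive definite for $r>0$.

For $r>2T\delta$ the metric is a warped product with the round fibre metric $\varphi^*h$. Its warping function is $f(r)$ for $r\leq L/2$ and $f(L-r)$ for $r\geq L/2$. Lemma 2.3(iii) and Remark 2.1(c) give $K\leq1$ in this region; on $E$ and at $q$ this follows by continuity. The inequality $f'>0$ gives the rest of hypothesis (i). Hypothesis (ii) is (3.5), since $R\geq\cosh 2T>1$.

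Proposition 3.1 now yields
$$\inj M=\pi,\qquad \diam M=\pi+2a<\pi+2\rho<\pi+\epsilon .$$

It remains to bound the volume. Choose $A$, depending only on $\varphi$, such that $h_s\leq A^2h$ for all $s$. We have $f\leq R\leq e^{2T+1}$ on $[0,L/2]$, and $L<\pi+2$. Therefore
$$\vol M\leq(\pi+2)\,\big(Ae^{2T+1}\big)^{n-1}\vol(S,h),$$
and the right side does not depend on $\epsilon$. \hfill$\Box$

\vspace{0.1in}

{\bf Theorem 3.6.} {\it Let $M$ be a twisted sphere of dimension $n\geq2$, for example the standard sphere. For every $\epsilon>0$ and every integer $N\geq2$ there is a Riemannian metric on $M$ with
$$K\leq1,\qquad \inj M=\pi,\qquad \diam M<\pi+\epsilon,\qquad \vol M>N,$$
in which $M$ contains $N$ points at mutual distances at least $\pi$.}

P r o o f. Use the metric of the previous proof, choosing first $T$ large and then $\delta$ small. Since $L/2-\rho>1/2$, formula (3.5) gives
$$\vol M\geq R^{n-1}\vol(S,h)\int_{-1/2}^{1/2}\cos^{n-1}z\,dz .$$
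As $R\geq\cosh2T$, we can arrange that $\vol M>N$ and $2R\geq N$.

Take $N$ equally spaced points on a great circle of $E$. Their mutual distances in $E$ are at least $2\pi R/N\geq\pi$. If two of them were at distance less than $\pi$ in $M$, a shortest geodesic between them would lie in $E$ by Proposition 3.1, which is impossible. \hfill$\Box$

\vspace{0.1in}

{\bf Corollary 3.7.} {\it On every smooth manifold homeomorphic to $S^n$, $n\neq4$, the supremum of $\inj/\diam$ over all Riemannian metrics is $1$. Hence, in every dimension $n\geq7$ in which exotic spheres exist, there is no $\epsilon>0$ such that $\inj M/\diam M>1-\epsilon$ forces $M$ to be diffeomorphic to a compact symmetric space of rank one. This remains so under the additional hypotheses $K\leq1$, $\inj M=\pi$ and $\vol M\leq V(n)$, for a suitable constant $V(n)$.}

Indeed, the only compact symmetric space of rank one homeomorphic to $S^n$ is the standard sphere, so it suffices to apply Theorem 3.4 to an exotic sphere. Exotic spheres exist, for instance, in all dimensions $n=4k-1\geq7$ [7].

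{\bf Corollary 3.8.} {\it For every $n\geq2$ and $\epsilon>0$, the metrics on $S^n$ with $K\leq1$, $\inj=\pi$ and $\diam<\pi+\epsilon$ do not form a precompact family in the Gromov--Hausdorff topology. Some of them are at Gromov--Hausdorff distance greater than $1$ from every $n$-dimensional compact symmetric space of rank one and diameter $\pi$.}

The first assertion follows from Theorem 3.6, since $N$ is arbitrary. For the second, note that there are finitely many such symmetric spaces. Choose $N$ so that any $N$ points in any one of them include two at distance less than $1$. A correspondence between such a space and the sphere of Theorem 3.6 then has distortion at least $\pi-1>2$.

{\bf Remark 3.9.} On an exotic sphere the supremum in Corollary 3.7 is not attained, because a Blaschke manifold homeomorphic to a sphere is round (see [8]). So the conclusion $\diam M<\pi+\epsilon$ in Theorem 3.4 cannot be improved to $\diam M=\pi$.

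{\bf Remark 3.10.} Our metrics have curvature $-\delta^{-2}$ at the poles, so they admit no lower curvature bound independent of $\epsilon$, of the kind assumed in [5]. They are also all defined on topological spheres. It remains to be seen whether, without curvature assumptions, a ratio $\inj M/\diam M$ close to $1$ forces $M$ to have the homeomorphism type, or at least the cohomology ring, of a compact symmetric space of rank one.

\vspace{0.2in}

{\bf References}

[1] M. Berger, {\it A panoramic view of Riemannian geometry}, Springer, Berlin, 2003.

[2] A.L. Besse, {\it Manifolds all of whose geodesics are closed}, Ergebnisse der Mathematik, Vol. 93, Springer, Berlin, 1978.

[3] M.R. Bridson \& A. Haefliger, {\it Metric spaces of non-positive curvature}, Grundlehren der mathematischen Wissenschaften, Vol. 319, Springer, Berlin, 1999.

[4] J. Cheeger \& D.G. Ebin, {\it Comparison theorems in Riemannian geometry}, North-Holland, Amsterdam, 1975.

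[5] O. Durumeric, {\it Manifolds with almost equal diameter and injectivity radius}, J. Differential Geom. {\bf 19} (1984) 453--474.

[6] F.T. Farrell \& L.E. Jones, {\it Negatively curved manifolds with exotic smooth structures}, J. Amer. Math. Soc. {\bf 2} (1989) 899--908.

[7] M. Kervaire \& J. Milnor, {\it Groups of homotopy spheres: I}, Ann. of Math. {\bf 77} (1963) 504--537.

[8] B. McKay, {\it Summary of progress on the Blaschke conjecture}, arXiv:1309.1326.

[9] J. Milnor, {\it Lectures on the $h$-cobordism theorem}, Princeton University Press, Princeton, 1965.

[10] OpenAI, {\it The metric Blaschke theorem}, preprint, September 2026, github.com/openai/math.

\end{document}
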